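\documentclass[11pt,leqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}

\numberwithin{equation}{section}
\setlist[enumerate]{label=\textit{(\roman*)},ref=\textit{(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Non-homogeneous cones and the Monge--Amp\`ere equation]
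{Non-homogeneous convex cones whose characteristic function solves the Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The logarithm of the characteristic function of a homogeneous convex cone solves the real Monge--Amp\`ere equation of Cheng and Yau, and its duality map is involutive. We show that these properties do not characterize homogeneous cones, by giving an explicit indecomposable counterexample in every dimension $n\geq 10$. On these cones the universal, the entropic and the canonical barrier agree. We also construct continuous families of counterexamples. The tubes over all these cones are not homogeneous, but their Bergman metrics are complete and Einstein. Hence Yau's conjecture on the Bergman metric fails for tube domains over convex cones.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

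\section{Introduction}

A proper convex cone $C$ carries two natural convex potentials. The first comes from integration. It is the logarithm $\Phi_C$ of the Koszul--Vinberg \emph{characteristic function}
\[
\varphi_C(x)\coloneqq\int_{C^*}e^{-\la x,y\ra}\,dy,
\]
and it defines the \emph{duality map} $x\mapsto x^*\coloneqq-\nabla\Phi_C(x)$ from $C$ to the dual cone $C^*$ \cite{vinberg}. The second comes from a non-linear equation. It is the convex solution of $\det D^2\Psi=e^{2\Psi}$ with infinite boundary values, due to Cheng and Yau \cite{cheng-yau77,cheng-yau82}, and its level sets are the hyperbolic affine spheres asymptotic to $\partial C$.

Both potentials appear in convex optimization. G\"uler \cite{guler} identified $\Phi_C$ with the universal barrier of Nesterov and Nemirovskii \cite{nesterov-nemirovskii}. The function $\Psi$ is the canonical barrier of Hildebrand \cite{hildebrand} and Fox \cite{fox}. The convex conjugate of $\Phi_{C^*}$ is the entropic barrier of Bubeck and Eldan \cite{bubeck-eldan}.

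If $C$ is homogeneous under its linear automorphisms, then equivariance yields the identities
\begin{gather}
\det D^2\Phi_C=c\,\varphi_C^2, \label{MA}\\
(x^*)^*=x, \label{involution}\\
\int_{C^*}\varphi_{C^*}(y)^{-s}e^{-\la x,y\ra}\,dy=c_s\,\varphi_C(x)^{1+s}\qquad(s\geq0) \label{gamma}
\end{gather}
with positive constants $c,c_s$; see \cite{vinberg,gindikin,sasaki80}. In particular, the three barriers agree up to additive constants. This raises the question whether \eqref{MA} or \eqref{involution} forces $C$ to be homogeneous. Sasaki \cite{sasaki88} related the behaviour of $\varphi_C$ at a smooth strictly convex boundary to the Fubini--Pick invariant. Truong and Tun\c cel \cite{truong-tuncel} showed that \eqref{involution} may fail for self-dual cones. Klartag \cite{klartag} expressed the defects in \eqref{MA} and \eqref{involution} through isotropic constants and Mahler volumes. To our knowledge, no non-homogeneous cone satisfying either identity was known.

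The complex counterpart of this question is a conjecture of Yau \cite[p.~679]{yau}: a bounded pseudoconvex domain whose Bergman metric is complete and Einstein should be homogeneous. This holds for smooth strongly pseudoconvex domains by Fu and Wong \cite{fu-wong}, Nemirovski and Shafikov \cite{nemirovski-shafikov}, and Huang and Xiao \cite{huang-xiao}. It also holds for domains of finite type in $\C^2$ \cite{savale-xiao}, for domains with real analytic boundary \cite{hsiao-huang-li} and for smooth Reinhardt domains \cite{yuan}. A counterexample in $\C^4$ was recently proposed by Bakkacha; see the account in \cite{h-extendible}.

In this paper we answer the real question in the negative, and we deduce that Yau's conjecture fails among tubes over convex cones. We call a proper cone \emph{exact} if it satisfies all of \eqref{MA}, \eqref{involution} and \eqref{gamma}.

\subsection{The counterexamples}
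For a positive definite hermitian $3\times3$ matrix $H$ with leading principal minors $M_1,M_2,M_3$, we consider the pivots
\[
d_1\coloneqq M_1,\qquad d_2\coloneqq M_2/M_1,\qquad d_3\coloneqq M_3/M_2 .
\]
For $k\geq1$, we set
\[
C_k\coloneqq\bigl\{(H,t)\in\Herm_3(\C)\times\R^k \bigm| H\succ0,\ |t|<d_2(H)\bigr\}.
\]

\begin{theointro}\label{theorem A}
The set $C_k$ is an indecomposable proper convex cone of dimension $9+k$ which is linearly isomorphic to its dual. Its characteristic function is a constant multiple of
\[
d_1^{-3}\,\bigl(d_2^2-|t|^2\bigr)^{-(k+3)/2}\,d_3^{-3}.
\]
The cone $C_k$ is exact, but it is not homogeneous.
\end{theointro}

It follows that the three barriers of $C_k$ agree (Proposition \ref{barriers}). We do not know the least dimension of a non-homogeneous exact cone.

The proof rests on a construction in Section \ref{section: construction}. We start from the description of homogeneous cones of rank three by generalized triangular matrices, due to Vinberg \cite{vinberg} and Rothaus \cite{rothaus}, and we let the middle diagonal entry range over a cone $\Omega$ instead of a half-line. Integrating out the off-diagonal entries, as in \cite{gindikin}, leaves one weight on $\Omega$ and one on its dual. Neither weight is a relative invariant of a transitive group, but in our examples the Laplace transform exchanges them, and so they cancel. A related use of quadratic maps, leading to local functional equations which do not come from prehomogeneous vector spaces, is due to Kogiso and Sato \cite{kogiso-sato}.

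\subsection{Families of exact cones}
For Theorem \ref{theorem A}, the cone $\Omega$ is a Lorentz cone. Taking an orthant instead, we obtain examples with moduli and with orbits of large codimension.

\begin{theointro}\label{theorem B}
For every $r\geq4$, there are uncountably many pairwise non-isomorphic indecomposable exact cones $C$ of dimension $5r$ such that every orbit of $\Aut(C)$ in $C$ has codimension at least $r-1$.
\end{theointro}

Theorems \ref{theorem A} and \ref{theorem B} are proved in Section \ref{section: examples}.

\subsection{Tube domains}
A convex potential on a cone $C\subset\R^n$ is a translation invariant K\"ahler potential on the tube $T_C\coloneqq\R^n+iC$. In Section \ref{section: tubes}, we use this to carry our results over to complex geometry.

\begin{theointro}\label{theorem C}
Let $C$ be one of the cones in Theorem \ref{theorem A} or Theorem \ref{theorem B}. Then $T_C$ is biholomorphic to a bounded pseudoconvex domain, its Bergman metric is complete and K\"ahler--Einstein, and its group of holomorphic automorphisms is not transitive.
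\end{theointro}

\subsection{Notation and conventions}
Vector spaces are finite dimensional and euclidean, and they are identified with their duals. A complex vector space is viewed as a real one. For a symmetric operator $S$, we write $S[v]\coloneqq\la Sv,v\ra$. The relation $f_1\doteq f_2$ means that $f_1=cf_2$ for a constant $c\in(0,\infty)$.

A \emph{proper cone} is a non-empty open convex cone $C$ whose closure contains no line. Its \emph{dual} $C^*$ consists of the vectors which pair positively with all of $\overline C\setminus\{0\}$. We denote by $\Aut(C)$ the group of linear automorphisms of $C$, by $\Aut^0(C)$ its identity component and by $\mathfrak{aut}(C)$ its Lie algebra. We call $C$ \emph{indecomposable} if it is not linearly isomorphic to a product of two proper cones of positive dimension.

\section{Exact cones}\label{section: exact}

We collect the facts on characteristic functions needed later and explain what exactness means for barriers. Throughout the section, $C$ is a proper cone of dimension $n$.

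\subsection{Characteristic functions}

\begin{art}\label{basic facts}
The function $\varphi_C$ is smooth, homogeneous of degree $-n$, and tends to infinity at $\partial C$ \cite[Chapter I]{faraut-koranyi}. If $T$ is a linear isomorphism from $C$ onto a cone $C'$, then
\begin{equation}\label{equivariance}
\varphi_{C'}\circ T\doteq\varphi_C .
\end{equation}
The probability measure $\varphi_C(x)^{-1}e^{-\la x,y\ra}dy$ on $C^*$ has mean $x^*$ and covariance $D^2\Phi_C(x)$. In particular, $D^2\Phi_C$ is positive definite. Homogeneity gives
\begin{equation}\label{euler}
\la x,x^*\ra=n,\qquad D^2\Phi_C(x)\,x=x^*.
\end{equation}
\end{art}

\subsection{Barriers}

\begin{art}
The \emph{universal barrier} and the \emph{entropic barrier} of $C$ are the functions
\[
x\longmapsto\log\vol\{y\in C^*\mid\la x,y\ra\leq1\}
\quad\text{and}\quad
x\longmapsto\sup_{y\in C^*}\bigl(-\la x,y\ra-\Phi_{C^*}(y)\bigr).
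\]
The \emph{canonical barrier} is the unique smooth convex function $\Psi$ on $C$ which tends to infinity at $\partial C$ and satisfies $\det D^2\Psi=e^{2\Psi}$ and $\Psi(\lambda x)=\Psi(x)-n\log\lambda$ for $\lambda>0$; see \cite{fox,hildebrand}.
\end{art}

\begin{prop}\label{barriers}
If $C$ satisfies \eqref{MA} and \eqref{involution}, then each of the three barriers differs from $\Phi_C$ by a constant.
\end{prop}

\begin{proof}
The universal barrier of any proper cone is $\Phi_C-\log n!$. For the canonical barrier, the claim follows from \eqref{MA} and uniqueness. By \eqref{involution}, the concave function in the definition of the entropic barrier has a critical point at $y=x^*$. The entropic barrier is therefore $-n-\Phi_{C^*}(x^*)$. By \eqref{involution} and \eqref{euler}, its gradient is $-D^2\Phi_C(x)(x^*)^*=-x^*=\nabla\Phi_C(x)$.
\end{proof}

\begin{rem}
Up to a factor depending only on $n$, the quotient $\det D^2\Phi_C(x)/\varphi_C(x)^2$ is a power of the isotropic constant of the convex body $\{y\in\overline{C^*}\mid\la x,y\ra=1\}$ \cite{klartag}. Thus Theorem \ref{theorem A} gives, in every dimension at least $9$, a convex body which is not projectively homogeneous although all its bounded projective images have the same isotropic constant.
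\end{rem}

\section{A construction of dual pairs of cones}\label{section: construction}

We attach a pair of dual cones to a composition of two quadratic maps. A single identity for the pairing gives convexity, the characteristic functions and the duality map.

\subsection{Triangular coordinates}

\begin{definition}\label{datum}
A \emph{datum} consists of euclidean spaces $E,U,V,W$, a proper cone $\Omega\subset E$ with $\Omega^*=\Omega$, quadratic maps $F\colon U\to\overline\Omega$ and $G\colon V\to\overline\Omega$ which vanish only at the origin, and a bilinear map $\mu\colon U\times V\to W$ such that
\begin{equation}\label{composition}
|\mu(u,v)|^2=\la F(u),G(v)\ra .
\end{equation}
The \emph{opposite datum} is obtained by exchanging $(U,F)$ with $(V,G)$.
\end{definition}

\begin{art}
We fix a datum. For $x,y\in E$, we define symmetric operators $F_y$ on $U$ and $G_x$ on $V$ by
\[
F_y[u]=\la F(u),y\ra,\qquad G_x[v]=\la x,G(v)\ra .
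\]
They are positive definite if $x,y\in\Omega$, and then we set
\[
f(y)\coloneqq(\det F_y)^{1/2},\qquad g(x)\coloneqq(\det G_x)^{1/2}.
\]
We write $\mu_u\coloneqq\mu(u,\cdot)$ and $\mu^v\coloneqq\mu(\cdot,v)$, and we put
\[
A\coloneqq1+\tfrac12(\dim U+\dim W),\qquad B\coloneqq1+\tfrac12(\dim V+\dim W).
\]
\end{art}

\begin{art}\label{coordinates}
Let $\Ecal\coloneqq\R\times U\times E\times V\times W\times\R$. We denote its elements by $Z=(z_1,\dots,z_6)$ and use the inner product
\[
\la Z,Z'\ra\coloneqq z_1z_1'+2\la z_2,z_2'\ra+\la z_3,z_3'\ra+2\la z_4,z_4'\ra+2\la z_5,z_5'\ra+z_6z_6' .
\]
We define two polynomial maps $X,Y\colon\R\times E\times\R\times U\times V\times W\to\Ecal$ by
\begin{align*}
X(a,x,b;u,v,w)\coloneqq{}&a\,\bigl(1,\,u,\,F(u),\,\mu_u^{\sf T}w,\,w,\,|w|^2\bigr)\\
&+\bigl(0,\,0,\,x,\,G_xv,\,0,\,G_x[v]+b\bigr),\\[3pt]
Y(\alpha,y,\beta;u',v',w')\coloneqq{}&\beta\,\bigl(|w'|^2,\,(\mu^{v'})^{\sf T}w',\,G(v'),\,v',\,w',\,1\bigr)\\
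&+\bigl(F_y[u']+\alpha,\,F_yu',\,y,\,0,\,0,\,0\bigr).
\end{align*}
Let $C$ and $C'$ be the images of $\R_{>0}\times\Omega\times\R_{>0}\times U\times V\times W$ under $X$ and $Y$, respectively. We call $C$ the \emph{cone of the datum}. After exchanging $z_1$ with $z_6$ and $z_2$ with $z_4$, the set $C'$ becomes the cone of the opposite datum, with $(\beta,y,\alpha)$ in the role of $(a,x,b)$. We refer to this as \emph{symmetry}.
\end{art}

\begin{lem}\label{jacobian}
The map $X$ is a diffeomorphism from $\R_{>0}\times\Omega\times\R\times U\times V\times W$ onto the open set
\[
\mathcal O\coloneqq\{Z\in\Ecal\mid z_1>0,\ z_3-F(z_2)/z_1\in\Omega\}.
\]
In particular, $C$ and $C'$ are open. The Jacobian determinants of their parametrizations satisfy
\[
|\det DX|\doteq a^{2A-2}g(x)^2,\qquad |\det DY|\doteq\beta^{2B-2}f(y)^2 .
\]
\end{lem}

\begin{proof}
The components $z_1,z_2,z_5,z_3,z_4,z_6$ of a point of $\mathcal O$ determine $a,u,w,x,v,b$ successively. With respect to these two orderings, the derivative of $X$ is block triangular with diagonal blocks $1$, $a\,\mathrm{id}_U$, $a\,\mathrm{id}_W$, $\mathrm{id}_E$, $G_x$, $1$. This proves the claims for $X$. Those for $Y$ follow by symmetry.
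\end{proof}

\begin{lem}\label{pairing}
For all values of the parameters, $X=X(a,x,b;u,v,w)$ and $Y=Y(\alpha,y,\beta;u',v',w')$ satisfy
\begin{equation}\label{master}
\begin{split}
\la X,Y\ra={}&a\alpha+\la x,y\ra+b\beta\\
&+a\,F_y[u+u']+\beta\,G_x[v+v']+a\beta\,|w+w'+\mu(u,v')|^2 .
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Write $X=aX_1+X_2$ and $Y=\beta Y_1+Y_2$ as in \ref{coordinates}. Using \eqref{composition}, we get
\begin{align*}
\la X_1,Y_1\ra&=|w'|^2+2\la\mu(u,v'),w'\ra+|\mu(u,v')|^2+2\la w,\mu(u,v')\ra+2\la w,w'\ra+|w|^2\\
&=|w+w'+\mu(u,v')|^2 .
\end{align*}
The other three products are
\begin{align*}
\la X_1,Y_2\ra&=\alpha+F_y[u']+2\la u,F_yu'\ra+F_y[u]=\alpha+F_y[u+u'],\\
\la X_2,Y_1\ra&=G_x[v']+2\la G_xv,v'\ra+G_x[v]+b=b+G_x[v+v'],
\end{align*}
and $\la X_2,Y_2\ra=\la x,y\ra$.
\end{proof}

\subsection{Convexity and duality}

\begin{prop}\label{duality}
The sets $C$ and $C'$ are proper cones and $C'=C^*$.
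\end{prop}

\begin{proof}
We claim that
\begin{equation}\label{dual description}
C=\{Z\in\Ecal\mid\la Z,Y\ra>0\text{ for all }Y\in\overline{C'}\setminus\{0\}\}.
\end{equation}
By \eqref{master}, the pairing is non-negative on $C\times\overline{C'}$. As $C$ is open, it is contained in the right hand side.

Conversely, let $Z$ belong to the right hand side. Note that $\overline{C'}$ contains all values of $Y$ with $\alpha,\beta\geq0$ and $y\in\overline\Omega$. Pairing $Z$ with $Y(1,0,0;0,0,0)$ gives $z_1>0$. For $y\in\overline\Omega\setminus\{0\}$, we have
\[
0<\bigl\la Z,\,Y(0,y,0;-z_2/z_1,0,0)\bigr\ra=\la z_3-F(z_2)/z_1,\,y\ra .
\]
Hence $Z\in\mathcal O$. By Lemma \ref{jacobian}, we may write $Z=X(a,x,b;u,v,w)$ with $a>0$, $x\in\Omega$ and $b\in\R$. Now \eqref{master} shows
\[
b=\bigl\la Z,\,Y(0,0,1;0,-v,\mu(u,v)-w)\bigr\ra>0 .
\]
This proves \eqref{dual description}. By symmetry, the same formula holds with $C$ and $C'$ exchanged. Therefore both sets are convex cones, each dual to the other. Since both are open and non-empty, they are proper.
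\end{proof}

\begin{prop}\label{indecomposable}
If $G(v_0)\in\Omega$ for some $v_0\in V$, then $C$ is indecomposable.
\end{prop}

\begin{proof}
For $(v,w)\in V\times W$, let $R(v,w)\coloneqq Y(0,0,1;0,v,w)\in\overline{C^*}\setminus\{0\}$. We pick $x\in\Omega$. By \eqref{master}, the vector $R(v,w)$ is orthogonal to the boundary point $X(1,x,0;0,-v,-w)$ of $C$. Near this point, $\partial C$ is the smooth hypersurface $\{b=0\}$ of $\mathcal O$, and so the supporting hyperplane there is unique. Hence $R(v,w)$ spans an extreme ray of $\overline{C^*}$.

Suppose that $C$ is a non-trivial product. Then so is $C^*$, and every extreme ray of $\overline{C^*}$ lies in one of the two factors. As $V\times W$ is connected, all $R(v,w)$ lie in the same factor. Hence there is a non-zero $Z\in\overline C$ such that
\[
\la Z,R(v,w)\ra=z_1|w|^2+2\la\mu(z_2,v),w\ra+\la z_3,G(v)\ra+2\la z_4,v\ra+2\la z_5,w\ra+z_6
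\]
vanishes identically. Then $z_1,z_4,z_5,z_6$ are zero, and
\[
\la F(z_2),G(v_0)\ra=|\mu(z_2,v_0)|^2=0,\qquad\la z_3,G(v_0)\ra=0 .
\]
Both $F(z_2)$ and $z_3$ lie in $\overline\Omega$, the latter because $z_3=aF(u)+x$ on $C$. Since $G(v_0)\in\Omega^*$, we get $z_2=0$ and $z_3=0$. This contradicts $Z\neq0$.
\end{proof}

From now on, we regard $a,x,b$ as functions on $C$ and $\alpha,y,\beta$ as functions on $C^*$.

\begin{lem}\label{integration}
For every measurable function $\psi\geq0$ on $\R_{>0}\times\Omega\times\R_{>0}$, we have
\[
\int_{C^*}\psi(\alpha,y,\beta)\,e^{-\la X,Y\ra}\,dY
\doteq\frac{a^{1-A}}{g(x)}\int\psi(\alpha,y,\beta)\,f(y)\,\beta^{B-1}e^{-a\alpha-\la x,y\ra-b\beta}\,d\alpha\,dy\,d\beta
\]
as functions of $X\in C$, with a constant independent of $\psi$.
\end{lem}

\begin{proof}
We pass to the coordinates of $C^*$, which contributes the factor $\beta^{2B-2}f(y)^2$ by Lemma \ref{jacobian}, and we insert \eqref{master}. Then we integrate over $w'$, $v'$ and $u'$, in this order. Up to constants, the three Gaussian integrals are
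\[
(a\beta)^{-\dim W/2},\qquad\beta^{-\dim V/2}g(x)^{-1},\qquad a^{-\dim U/2}f(y)^{-1}.
\]
Their product is $a^{1-A}\beta^{1-B}g(x)^{-1}f(y)^{-1}$, and the claim follows.
\end{proof}

\subsection{Matched data}
The next definition makes precise the requirement that the Laplace transform exchanges the weights $f$ and $g$.

\begin{definition}\label{matched}
A datum is \emph{matched} if there are a number $\nu>0$ and a smooth homogeneous function $\delta\colon\Omega\to\R_{>0}$ with the following properties.
\begin{enumerate}
\item\label{m1} The map $\iota\coloneqq\nabla\log\delta$ is an involution of $\Omega$.
\item\label{m2} We have $f(\iota(x))^2\,|\det D\iota(x)|\doteq g(x)^2\,\delta(x)^{-2\nu}$.
\item\label{m3} For every $s\geq0$, we have
\begin{align*}
\int_\Omega f(y)\,\delta(y)^se^{-\la x,y\ra}\,dy&\doteq g(x)\,\delta(x)^{-s-\nu},\\
\int_\Omega g(x)\,\delta(x)^se^{-\la x,y\ra}\,dx&\doteq f(y)\,\delta(y)^{-s-\nu}.
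\end{align*}
\end{enumerate}
\end{definition}

\begin{thm}\label{matched is exact}
The cone $C$ of a matched datum is exact, and
\begin{equation}\label{characteristic functions}
\varphi_C\doteq a^{-A}\,\delta(x)^{-\nu}\,b^{-B},\qquad
\varphi_{C^*}\doteq\alpha^{-A}\,\delta(y)^{-\nu}\,\beta^{-B}.
\end{equation}
Its duality map is given by
\begin{equation}\label{duality map}
X(a,x,b;u,v,w)^*=Y\Bigl(\frac Aa,\ \nu\,\iota(x),\ \frac Bb;\ -u,\ -v,\ \mu(u,v)-w\Bigr).
\end{equation}
\end{thm}

\begin{proof}
Let $s\geq0$. We apply Lemma \ref{integration} to $\psi=(\alpha^A\delta(y)^\nu\beta^B)^s$. The integrals over $\alpha$ and $\beta$ are Gamma integrals, and the integral over $y$ is given by Definition \ref{matched}\ref{m3}. We obtain
\begin{equation}\label{laplace}
\begin{split}
\int_{C^*}\bigl(\alpha^A\delta(y)^\nu\beta^B\bigr)^se^{-\la X,Y\ra}\,dY
&\doteq\frac{a^{1-A}}{g(x)}\cdot a^{-As-1}\cdot g(x)\,\delta(x)^{-\nu s-\nu}\cdot b^{-Bs-B}\\
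&=\bigl(a^{-A}\delta(x)^{-\nu}b^{-B}\bigr)^{1+s}.
\end{split}
\end{equation}
The case $s=0$ is the first formula in \eqref{characteristic functions}. The opposite datum is also matched, so the second formula follows by symmetry. Then \eqref{laplace} is the identity \eqref{gamma}.

Next we fix $X_0=X(a,x,b;u,v,w)\in C$ and denote by $Y_0\in C^*$ the right hand side of \eqref{duality map}. Consider the function
\[
\Lambda(X,Y)\coloneqq\la X,Y\ra+\Phi_C(X)+\Phi_{C^*}(Y)
\]
on $C\times C^*$. By \eqref{master} and \eqref{characteristic functions}, it is given in our coordinates as the sum of a constant, of the three non-negative terms in the second line of \eqref{master}, and of
\[
\bigl(a\alpha-A\log(a\alpha)\bigr)+\bigl(\la x,y\ra-\nu\log\delta(x)-\nu\log\delta(y)\bigr)+\bigl(b\beta-B\log(b\beta)\bigr).
\]
The three non-negative terms vanish at $(X_0,Y_0)$, hence so do their differentials. The displayed function is critical where
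\[
a\alpha=A,\qquad b\beta=B,\qquad y=\nu\,\iota(x),\qquad x=\nu\,\iota(y).
\]
The first three equations hold at $(X_0,Y_0)$ by the choice of $Y_0$. The fourth follows from the third, since $\iota$ is an involution which is homogeneous of degree $-1$. Thus $(X_0,Y_0)$ is a critical point of $\Lambda$. In linear coordinates, this says $X_0^*=Y_0$ and $Y_0^*=X_0$. We have proved \eqref{duality map} and \eqref{involution}.

Finally, $\det D^2\Phi_C$ is the absolute value of the Jacobian determinant of the duality map. The map $(u,v,w)\mapsto(-u,-v,\mu(u,v)-w)$ preserves volume, and $f$ is homogeneous. Hence \eqref{duality map}, Lemma \ref{jacobian} and Definition \ref{matched}\ref{m2} give
\[
\det D^2\Phi_C\doteq
\frac{b^{2-2B}f(\iota(x))^2}{a^{2A-2}g(x)^2}\cdot\frac{|\det D\iota(x)|}{a^2b^2}
\doteq a^{-2A}\,\delta(x)^{-2\nu}\,b^{-2B}\doteq\varphi_C^2 .
\]
This is \eqref{MA}.
\end{proof}

\section{The examples}\label{section: examples}

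We now give two kinds of matched data. In both cases $\varphi_C^2$ is a rational function, and we control the automorphisms of $C$ through its zeros and poles. Real polynomials are factored over $\C$.

\subsection{Hermitian matrices and Lorentz cones}

\begin{art}\label{lorentz datum}
Let $k\geq1$. We write the elements of $E\coloneqq\R\times\R^k$ as $x=(x_0,t)$, and we set $e\coloneqq(1,0)$ and $\Omega\coloneqq\{x_0>|t|\}$. Let
\[
U=V=W\coloneqq\C,\qquad F(u)\coloneqq|u|^2e,\qquad G(v)\coloneqq|v|^2e,\qquad\mu(u,v)\coloneqq uv .
\]
This datum is equal to its opposite. We have $A=B=3$. As $F_y=y_0\,\mathrm{id}$ and $G_x=x_0\,\mathrm{id}$ act on real planes, we get $f(y)=y_0$ and $g(x)=x_0$.
\end{art}

\begin{lem}\label{lorentz matched}
The datum in \ref{lorentz datum} is matched, with $\delta(x)=x_0^2-|t|^2$ and $\nu=(k+3)/2$.
\end{lem}

\begin{proof}
We have $\iota(x)=2(x_0,-t)/\delta(x)$ and $\delta(\iota(x))=4/\delta(x)$. Hence $\iota$ is an involution of $\Omega$, and $f(\iota(x))=2g(x)/\delta(x)$. The dilations and the identity component of the Lorentz group act together transitively on $\Omega$. Equivariance therefore gives
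\[
|\det D\iota(x)|\doteq\delta(x)^{-(k+1)},\qquad
\int_\Omega\delta(y)^se^{-\la x,y\ra}\,dy\doteq\delta(x)^{-s-(k+1)/2}\quad(s\geq0).
\]
The first formula proves \ref{m2} of Definition \ref{matched}. Applying $-\partial/\partial x_0$ to the second yields
\[
\int_\Omega y_0\,\delta(y)^se^{-\la x,y\ra}\,dy\doteq x_0\,\delta(x)^{-s-(k+3)/2},
\]
which is \ref{m3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem A}]
For the datum in \ref{lorentz datum}, we write $z_3=(z_{3,0},t)$ and identify $Z\in\Ecal$ with $(H,t)\in\Herm_3(\C)\times\R^k$, where
\[
H=\begin{pmatrix}z_1&z_2&z_5\\ \bar z_2&z_{3,0}&z_4\\ \bar z_5&\bar z_4&z_6\end{pmatrix}.
\]
Since $\mu_u^{\sf T}w=\bar uw$, the point $X(a,(x_0,t),b;u,v,w)$ corresponds to
\[
\bigl(\overline N^{\sf T}\diag(a,x_0,b)\,N,\ t\bigr),\qquad
N=\begin{pmatrix}1&u&w\\0&1&v\\0&0&1\end{pmatrix}.
\]
Hence $a=d_1$, $x_0=d_2$ and $b=d_3$, and the cone of the datum is $C_k$. By Proposition \ref{duality}, it is a proper cone, and by symmetry it is isomorphic to its dual. It is indecomposable by Proposition \ref{indecomposable}, because $G(1)=e$. Lemma \ref{lorentz matched} and Theorem \ref{matched is exact} show that it is exact and give its characteristic function.

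It remains to prove that $C_k$ is not homogeneous. With $P\coloneqq M_2^2-M_1^2|t|^2$, we have
\[
\varphi_{C_k}^2\doteq\frac{M_1^{2k}\,M_2^{6}}{P^{k+3}\,M_3^{6}} .
\]
The minors $M_1,M_2,M_3$ are irreducible of different degrees. Moreover, $P\equiv|z_2|^4$ modulo $M_1$ and $P\equiv-M_1^2|t|^2$ modulo $M_2$, so neither $M_1$ nor $M_2$ divides $P$. The fraction is thus in lowest terms.

By \eqref{equivariance}, an automorphism of $C_k$ permutes the irreducible factors of the numerator and of the denominator up to scalars. The connected group $\Aut^0(C_k)$ therefore multiplies each factor by a scalar. Hence each of its elements multiplies the function
\[
\frac{P}{M_2^2}=1-\frac{|t|^2}{d_2^2}
\]
by a scalar. This function maps $C_k$ onto $(0,1]$, so the scalar is $1$. We have found a non-constant rational function which is invariant under $\Aut^0(C_k)$. Consequently, $\Aut(C_k)$ has no open orbit.
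\end{proof}

\subsection{Planes in $\C^r$ and orthants}

\begin{art}\label{orthant datum}
Let $r\geq4$ and let $L\subset\C^r$ be a complex subspace of dimension two. We denote by $p_{ij}$ the Pl\"ucker coordinates of an orthonormal basis of $L$, and we assume that $p_{ij}\neq0$ for all $i\neq j$. Let $E\coloneqq\R^r$ and $\Omega\coloneqq\R_{>0}^r$. We set $U\coloneqq L$ and
\[
V\coloneqq\Bigl\{v\in\C^r\Bigm|\sum_iu_iv_i=0\text{ for all }u\in L\Bigr\},\qquad
W\coloneqq\Bigl\{w\in\C^r\Bigm|\sum_iw_i=0\Bigr\}.
\]
The maps
\[
F(u)\coloneqq(|u_i|^2)_i,\qquad G(v)\coloneqq(|v_i|^2)_i,\qquad\mu(u,v)\coloneqq(u_iv_i)_i
\]
satisfy \eqref{composition}. We denote the cone of this datum by $C_L$. It has dimension $5r$, and we have $A=r+2$ and $B=2r-2$.
\end{art}

\begin{lem}\label{orthant matched}
The datum in \ref{orthant datum} is matched, with $\delta(x)=x_1\cdots x_r$ and $\nu=2$. Moreover,
\begin{equation}\label{f and g}
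f(y)=\sum_{i<j}|p_{ij}|^2y_iy_j,\qquad g(x)=\sum_{i<j}|p_{ij}|^2\prod_{l\neq i,j}x_l .
\end{equation}
\end{lem}

\begin{proof}
The operators $F_y$ and $G_x$ are hermitian, so $f(y)$ and $g(x)$ are their complex determinants. We extend the orthonormal basis of $L$ to the rows of a unitary matrix. The complex conjugates of the remaining rows form an orthonormal basis of $V$. Complementary minors of a unitary matrix have the same absolute value. Hence \eqref{f and g} follows from the Cauchy--Binet formula.

The map $\iota(x)=(1/x_i)_i$ is an involution of $\Omega$ with $|\det D\iota|=\delta^{-2}$. By \eqref{f and g}, we have
\begin{equation}\label{exchange}
f\circ\iota=g/\delta,\qquad g\circ\iota=f/\delta .
\end{equation}
This gives \ref{m1} and \ref{m2} of Definition \ref{matched}. If a homogeneous polynomial $h$ of degree $m$ has degree at most one in each variable, then integration of each monomial gives
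\[
\int_\Omega h(y)\,\delta(y)^se^{-\la x,y\ra}\,dy=\Gamma(s+1)^r\,(s+1)^m\,h(\iota(x))\,\delta(x)^{-s-1}.
\]
For $h=f$ and $h=g$, this and \eqref{exchange} prove \ref{m3}.
\end{proof}

\begin{lem}\label{isomorphisms}
Let $L,L'\subset\C^r$ be as in \ref{orthant datum}, and mark the objects attached to $L'$ by a prime. For every linear isomorphism $T\colon C_L\to C_{L'}$, there are a permutation $\sigma$ of $\{1,\dots,r\}$ and positive numbers $c,\chi_1,\dots,\chi_r$ such that
\[
x_i'\circ T=\chi_i\,x_{\sigma(i)},\qquad|p'_{ij}|^2=c\,\chi_i\chi_j\,|p_{\sigma(i)\sigma(j)}|^2\qquad(i\neq j).
\]
\end{lem}

\begin{proof}
We first describe the divisor of the rational function $\varphi_{C_L}\doteq a^{-A}(x_1\cdots x_r)^{-2}b^{-B}$ on the complexification of $\Ecal$. We have $a=z_1$ and $x_i=q_i/a$, where
\[
q_i\coloneqq z_1z_{3,i}-|z_{2,i}|^2
\]
is a quadratic form of rank four and hence irreducible. Put $\zeta\coloneqq z_4-\mu_{z_2}^{\sf T}z_5/a$. On the open set $\{a\neq0\}$, the functions $a,x,z_2,\zeta,z_5,z_6$ form a system of algebraic coordinates, and
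\[
b=z_6-|z_5|^2/a-G_x^{-1}[\zeta].
\]
On this open set, $b$ is regular outside $\{g(x)=0\}$. It has a pole along every component of this hypersurface, because $\det G_x^{-1}=g(x)^{-2}$ does. Since $b$ is monic of degree one in $z_6$, its divisor of zeros is a single reduced irreducible hypersurface whose equation involves $z_6$. By \eqref{f and g}, no $x_i$ divides $g$. As $B>2$, we draw two conclusions:
\begin{enumerate}
\item\label{poles} the quadrics $\{q_i=0\}$ are precisely the non-linear irreducible hypersurfaces along which $\varphi_{C_L}$ has a pole of order two;
\item\label{zeros} on $\{a\neq0\}$, the divisor of zeros of $\varphi_{C_L}$ has support $\{g(x)=0\}$.
\end{enumerate}

By \eqref{equivariance} and \ref{poles}, there is a permutation $\sigma$ with $q_i'\circ T\doteq q_{\sigma(i)}$. The partial derivatives of $q_i$ span the space generated by the linear forms $z_1$, $z_{3,i}$, $\re z_{2,i}$ and $\im z_{2,i}$. Since $p_{ij}\neq0$, these spaces for two indices $i\neq j$ intersect in the line spanned by $z_1$. It follows that $a'\circ T\doteq a$, and so $x_i'\circ T=\chi_ix_{\sigma(i)}$ with $\chi_i>0$.

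Now \ref{zeros} shows that the polynomials $g'(\chi_1x_{\sigma(1)},\dots,\chi_rx_{\sigma(r)})$ and $g(x)$ have the same zeros in $\C^r$. Both have degree at most one in each variable, so they are squarefree and therefore proportional. Comparing coefficients in \eqref{f and g} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem B}]
The cone $C_L$ is exact by Lemma \ref{orthant matched} and Theorem \ref{matched is exact}. As all $p_{ij}$ are non-zero, $L$ contains no coordinate axis. Hence $V$ lies in no coordinate hyperplane, and it contains a vector $v_0$ with $G(v_0)\in\Omega$. By Proposition \ref{indecomposable}, the cone $C_L$ is indecomposable.

We apply Lemma \ref{isomorphisms} to $T\in\Aut^0(C_L)$. By connectedness, $\sigma$ is the identity. Then all products $\chi_i\chi_j$ with $i\neq j$ are equal, which gives $\chi_1=\dots=\chi_r$. Thus the submersion $(x_1/x_r,\dots,x_{r-1}/x_r)$ from $C_L$ to $\R_{>0}^{r-1}$ is invariant under $\Aut^0(C_L)$, and all orbits have codimension at least $r-1$.

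Lemma \ref{isomorphisms} also shows that the isomorphism class of $C_L$ determines the number $|p_{12}p_{34}|/|p_{13}p_{24}|$ up to finitely many possibilities. If $L$ is spanned by $(1,\dots,1)$ and $(\lambda_1,\dots,\lambda_r)$ with distinct $\lambda_i\in\C$, then this number is
\[
\frac{|\lambda_1-\lambda_2|\,|\lambda_3-\lambda_4|}{|\lambda_1-\lambda_3|\,|\lambda_2-\lambda_4|}.
\]
It takes uncountably many values, so there are uncountably many isomorphism classes.
\end{proof}

\section{Tube domains}\label{section: tubes}

Let $C\subset\R^n$ be a proper cone. The tube $T_C=\R^n+iC$ is convex. Since $C$ lies in a simplicial cone, $T_C$ lies in a product of half-planes, and so it is biholomorphic to a bounded pseudoconvex domain. We compute its Bergman metric for exact $C$, and then compare its automorphisms with those of $C$.

\subsection{The Bergman metric}

\begin{art}
By Kor\'anyi \cite{koranyi}, the Bergman kernel of $T_C$ is given on the diagonal by
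\begin{equation}\label{bergman kernel}
K(z,z)=\frac1{(2\pi)^n}\int_{C^*}\frac{e^{-2\la\im z,\,y\ra}}{\varphi_{C^*}(2y)}\,dy .
\end{equation}
We also use that a non-negative random variable $\xi$ with log-concave density satisfies $\mathbb E\xi^2\leq2(\mathbb E\xi)^2$ \cite{karlin-proschan-barlow}.
\end{art}

\begin{prop}\label{einstein}
If $C$ is exact, then $K(z,z)\doteq\varphi_C(\im z)^2$, and the Bergman metric of $T_C$ is complete and K\"ahler--Einstein.
\end{prop}

\begin{proof}
The formula for $K$ follows from \eqref{bergman kernel} and from \eqref{gamma} with $s=1$. The Bergman metric therefore has the matrix
\[
\gamma\coloneqq\bigl(\partial_j\bar\partial_l\log K(z,z)\bigr)_{j,l}=\tfrac12D^2\Phi_C(\im z).
\]
By \eqref{MA}, we have $\det\gamma\doteq K(z,z)$. Hence the Ricci tensor is $-\gamma$.

We turn to completeness. Differentiating \eqref{involution} gives $D^2\Phi_C(x)^{-1}=D^2\Phi_{C^*}(x^*)$. Let $y\in\overline{C^*}\setminus\{0\}$ and $\ell\coloneqq\la\cdot,y\ra$. With respect to the metric $D^2\Phi_C$, the squared norm of $d\ell$ at $x$ is $D^2\Phi_{C^*}(x^*)[y]$. By \ref{basic facts}, this is the variance of $\ell$ for the probability measure on $C$ with density proportional to $e^{-\la\cdot,x^*\ra}$. This measure is log-concave and has mean $(x^*)^*=x$. So $\ell$ is a non-negative random variable with log-concave density and mean $\ell(x)$, and its variance is at most $\ell(x)^2$. We conclude that $|d\log\ell|\leq1$ on $C$.

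It follows that a curve in $C$ of length at most $R$ starting at $x$ stays in
\[
\bigl(e^{-R}x+\overline C\bigr)\cap\bigl(e^Rx-\overline C\bigr),
\]
which is a compact subset of $C$. Hence the imaginary part of a curve of finite Bergman length stays in a compact subset of $C$. Over such a set, $\gamma$ is comparable to the euclidean metric. The curve is thus relatively compact in $T_C$, and the Bergman metric is complete.
\end{proof}

\subsection{Holomorphic automorphisms}

\begin{art}\label{KMO}
The holomorphic automorphisms of $T_C$ form a real Lie group whose Lie algebra $\mathfrak g$ consists of the complete holomorphic vector fields. By a theorem of Kaup, Matsushima and Ochiai \cite{kaup-matsushima-ochiai}, we have
\[
\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1 .
\]
Here $\mathfrak g_{-1}=\R^n$ consists of the real constant vector fields, $\mathfrak g_0=\mathfrak{aut}(C)$ acts by linear vector fields, and the elements of $\mathfrak g_1$ are homogeneous quadratic polynomial vector fields.
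\end{art}

\begin{lem}\label{orbits}
For $x\in C$, the real codimension in $T_C$ of the orbit of $ix$ under the holomorphic automorphisms is equal to the codimension in $C$ of the orbit of $x$ under $\Aut(C)$.
\end{lem}

\begin{proof}
We write an element of $\mathfrak g_1$ as $z\mapsto Q(z,z)$ with $Q$ symmetric and complex bilinear. Up to sign, its bracket with $\xi\in\mathfrak g_{-1}$ is $z\mapsto2Q(\xi,z)$. This lies in $\mathfrak g_0$ and hence is real. So $Q$ has real coefficients, and $Q(ix,ix)=-Q(x,x)\in\R^n$. By \ref{KMO}, the tangent space of the orbit at $ix$ is therefore $\R^n+i\,\mathfrak{aut}(C)x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem C}]
The cone $C$ is exact, so the Bergman metric of $T_C$ is complete and K\"ahler--Einstein by Proposition \ref{einstein}. We have seen in Section \ref{section: examples} that $\Aut(C)$ has no open orbit. By Lemma \ref{orbits}, the tube $T_C$ is not homogeneous.
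\end{proof}

\end{document}
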